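\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\LP}{\mathrm{LP}}

\title{Trading Connectivity for Sparsity in Directed $k$-Arc-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $\bigl(1+O((\log^4 n/k)^{1/3})\bigr)$-approximation algorithm for the $k$-arc-connected spanning multi-subgraph problem in $n$-vertex digraphs with arbitrary nonnegative costs. The guarantee is relative to the cut LP, and it tends to $1$ as soon as $k$ grows faster than $\log^4 n$. To our knowledge, the best previous ratio was $2$ for all $k=o(n)$.

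As in the ghost value augmentation of Hershkowitz, Klein, and Zenklusen for undirected graphs, we give up an additive amount of connectivity to make the intermediate linear programs very sparse. Digraphs can have exponentially many minimum cuts, and small losses on different cuts can add up. We prevent this by relaxing along a decomposition of the solution into walks, obtained from Mader's construction of $k$-arc-connected digraphs.
\end{abstract}

\section{Introduction}

Buying a cheap network that survives any $k-1$ link failures is a basic task in network design. When links are one-way and may be bought in several copies, it is the \emph{$k$-arc-connected spanning multi-subgraph} problem ($k$-ACSM). The input is a strongly connected digraph $G=(V,A)$ on $n\ge2$ vertices, costs $c\colon A\to\mathbb{Q}_{\ge0}$, and an integer $k\ge1$. We look for a cheapest multiset of arcs such that at least $k$ of them leave every nonempty proper subset of $V$. For $k=1$ this is the minimum-cost strongly connected spanning subgraph problem.

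A $2$-approximation is obtained by buying out-arborescences and in-arborescences separately. This goes back to Frederickson and J\'aJ\'a~\cite{FJ81}; see also Khuller and Vishkin~\cite{KV94}, and Zhou~\cite{Zho26} for a recent faster algorithm with the same ratio. Unit costs are much easier. There, Gabow, Goemans, Tardos, and Williamson~\cite{GGTW09} obtained the ratio $1+2/k$, and Laekhanukit, Oveis Gharan, and Singh~\cite{LOS12} obtained $1+1/k$. For general costs, the only way to beat $2$ that we are aware of is to round up a vertex of the LP relaxation. This gives $1+O(n/k)$, which helps only when $k=\Omega(n)$.

In undirected graphs, much smaller values of $k$ suffice. Karger~\cite{Kar99} showed that randomized rounding gives the ratio $1+O(\sqrt{\log n/k})$. Pritchard~\cite{Pri11} conjectured that $1+O(1/k)$ is achievable. After a $1+O(1/\sqrt k)$ bound by Karlin, Klein, Oveis Gharan, and Zhang~\cite{KKOZ22}, the conjecture was proved by Hershkowitz, Klein, and Zenklusen~\cite{HKZ24}. Their rounding theorem has since been sharpened~\cite{NC25,KS25,Nut25,FKK26}. All of these results rely on the structure of undirected cuts. To our knowledge it was open whether the directed ratio tends to $1$ in any regime with $k=o(n)$. We answer this question.

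\begin{quote}\centering
Directed $k$-arc-connectivity with parallel copies can be approximated within $1+o(1)$ whenever $k=\omega(\log^4 n)$.
\end{quote}

Write $\delta^+(S)$ and $\delta^-(S)$ for the arcs leaving and entering $S$, and let $x(F)=\sum_{a\in F}x_a$ and $c(x)=\sum_a c_ax_a$. We compare our solution with the cut relaxation
\begin{equation}\label{lp:acsm}
\begin{array}{rrcll}
\min & c(x) \\
& x(\delta^+(S)) &\ge& k & \forall\, \emptyset\ne S\subsetneq V,\\
& x &\in& \mathbb{R}^A_{\ge0},
\end{array}\tag{$k$-ACSM LP}
\end{equation}
whose optimal value we denote by $\LP_k$.

\begin{theorem}\label{thm:main}
There are a constant $C$ and a deterministic polynomial-time algorithm that, given any $k$-ACSM instance, returns a feasible solution of cost at most
\[
\Bigl(1+C\Bigl(\frac{\log^4 n}{k}\Bigr)^{1/3}\Bigr)\cdot \LP_k .
\]
\end{theorem}

In particular, the same factor bounds the integrality gap of the relaxation. We can also phrase the result as in~\cite{HKZ24}, with the loss in the connectivity instead of the cost.

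\begin{corollary}\label{cor:additive}
One can compute in polynomial time a multiset of arcs that costs at most $\LP_k$ and has arc-connectivity at least $k-O(k^{2/3}\log^{4/3}n)$.
\end{corollary}
\begin{proof}
Let $k'\ge0$ be the largest integer with $k'+C(k')^{2/3}\log^{4/3}n\le k$. Then $k'\ge k-Ck^{2/3}\log^{4/3}n-1$. If $k'=0$, return no arcs. Otherwise apply Theorem~\ref{thm:main} with $k'$. Since $\LP_{k'}=(k'/k)\LP_k$, the cost is at most $\LP_k$.
\end{proof}

Theorem~\ref{thm:main} is a directed counterpart of Karger's theorem, not of the stronger theorem of~\cite{HKZ24}. We do not remove the dependence on $n$, and we do not improve on the ratio $2$ for constant $k$. Our method also needs parallel copies, so it does not apply when each arc may be bought only once.

Section~\ref{sec:barriers} explains the obstacles and our approach. Section~\ref{sec:rounding} derives Theorem~\ref{thm:main} from a rounding theorem. We present the rounding algorithm in Section~\ref{sec:alg} and analyze it in Section~\ref{sec:analysis}.

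\subsection{Directed Barriers and How Threads Overcome Them}\label{sec:barriers}

\paragraph{The Undirected Approach.}
The algorithm of~\cite{HKZ24} repeatedly solves the LP. It contracts tight sets with few fractional boundary edges, and it adds free \emph{ghost values} to restore uncrossing. Both operations give up a little connectivity, and together they keep every intermediate vertex solution very sparse. The losses do not pile up, because a cut that crosses two disjoint contracted sets has about $k/2$ edges inside each of them. We also exchange additive slack for sparsity, but we need a different relaxation step.

\paragraph{A Barrier in Digraphs.}
Consider vertices $r,t,v_1,\dots,v_k$. For each $i$, put value $k$ on $(t,v_i)$ and on $(v_i,r)$, value $1$ on $(v_i,t)$, and value $1/2$ on each of two parallel arcs $(r,v_i)$. This vector is feasible. For each of the $2^k$ index sets $I$, the set $\{t\}\cup\{v_i:i\in I\}$ is entered by value exactly $k$.

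Independent rounding fails on this vector, although $k\gg\log n$. About $k/4$ of the $v_i$ receive no arc from $r$, and together with $t$ they form a set of in-degree about $3k/4$. Relaxing tight sets with few fractional arcs is also unsafe. Each set $\{t,v_i\}$ is of this kind, but if each of them loses one unit, then their union loses $k$.

There is a simple remedy in this example. We concatenate the two half arcs into $v_i$ with the arc $(v_i,t)$. All fractional arcs then end at the single vertex $t$, and each $v_i$ has been bypassed by only one unit. In general, we must decide along which arcs to extend the fractional ones, and where to stop.

\paragraph{Overcoming the Barrier with Threads and Hubs.}
Mader's construction of $k$-arc-connected digraphs~\cite{Mad82} provides the directions. It orders the vertices and splits the solution into walks, which we call \emph{threads}. The connectivity of every cut is then witnessed by the visits of the threads to one vertex, namely the highest vertex on one side of the cut. Hence it suffices to bound the loss at each vertex separately.

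We process arcs by cost scale and extend them along their threads until they reach a small set of \emph{hubs}. The hubs are chosen so that every other vertex is bypassed only a few times. Arcs between hubs can be sparsified by solving an LP, whose tight constraints now have rank linear in the number of hubs.

Two complications arise. First, bypassing a vertex can invalidate visits to other vertices that relied on it. We repair this by detaching closed walks from the threads. Second, a thread may end before it reaches a hub. Its last arc can then be redirected to any higher vertex, which allows us to use the linear grouping of Fernandez de la Vega and Lueker~\cite{FL81}.

At the end, the solution is supported on a set of arcs whose total cost is a small fraction of $\LP_k$, and we round up. Building a light subgraph scale by scale on few representatives is familiar from the study of light spanners; see, e.g.,~\cite{LS20}.

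\section{The Rounding Theorem}\label{sec:rounding}

We replace $G$ by the complete digraph on $V$ and $c$ by shortest-path distances, so that $c$ satisfies the triangle inequality. This does not increase $\LP_k$. A solution of the new instance is mapped back at equal cost by replacing each arc with a shortest path, which decreases no cut.

We call a nonnegative vector $x$ on the ordered pairs of vertices \emph{$K$-connected} if $x(\delta^+(S))\ge K$ for all $\emptyset\ne S\subsetneq V$. Integral vectors are identified with multi-digraphs. Loops have cost $0$ and cross no cut. Let
\[
L=\lceil\log_2 n\rceil+1\qquad\text{and}\qquad \Delta=\max_{u,v\in V}c(u,v).
\]
A $k$-connected vector $y$ supports a flow of value $k$ between any two vertices. Therefore
\begin{equation}\label{eq:diam}
\Delta\le c(y)/k .
\end{equation}

\begin{theorem}[Rounding Theorem]\label{thm:rounding}
Let $c$ satisfy the triangle inequality, let $y$ be a $k$-connected rational vector, and let $q\ge96$ be an integer with $k\ge q^3L^4$. In time polynomial in $k$ and the input size, one can compute an integral $k$-connected vector $z$ with
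\[
c(z)\le\Bigl(1+\frac{240}{q}\Bigr)c(y).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute an optimal LP solution $y$ with the ellipsoid method~\cite{GLS81}, and let $q=\lfloor(k/L^4)^{1/3}\rfloor$.

If $q<96$, buy $k$ copies of a cheapest out-arborescence and $k$ copies of a cheapest in-arborescence with a common root. By Edmonds' description of the dominant of the arborescence polytope~\cite{Edm67}, each of these two arborescences costs at most $c(y)/k$. The ratio is therefore at most $2$, which suffices in this range.

If $k\ge n^3$, return $\lceil y\rceil$. By~\eqref{eq:diam} it costs at most $c(y)+n^2\Delta\le(1+k^{-1/3})c(y)$.

In the remaining case, $k<n^3$ and $q\ge96$. Theorem~\ref{thm:rounding} then runs in polynomial time and gives the claimed ratio.
\end{proof}

\section{The Rounding Algorithm}\label{sec:alg}

We first define the structure along which the algorithm relaxes.

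\begin{definition}[Certificate]\label{def:cert}
Fix a linear order on $V$ and call its highest vertex the \emph{top}. A \emph{thread} is a walk with at least one arc. Its first and last positions are its \emph{ends}, and its other positions are \emph{visits}. We compare positions by comparing their vertices.

A \emph{$K$-certificate} of a multi-digraph $D$ is a linear order on $V$ together with a partition of the arcs of $D$ into threads such that:
\begin{enumerate}[(C1),nosep]
\item every visit is lower than both ends of its thread;
\item between any two visits to the same vertex on one thread there is a higher visit;
\item every vertex other than the top receives at least $K$ visits.
\end{enumerate}
\end{definition}

The next lemma is a reformulation of Mader's construction. We prove it in Section~\ref{sec:cert}.

\begin{lemma}\label{lem:cert}
Let $K\ge1$ be an integer. A multi-digraph is $K$-connected if and only if it has a $K$-certificate. In that case a certificate can be computed in time polynomial in the number of arcs.
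\end{lemma}

Our relaxation step is the following lemma, proved in Section~\ref{sec:cuts}. It removes any given set of marked arcs at a loss in connectivity that does not depend on their number.

\begin{lemma}[Relaxation]\label{lem:relax}
Let $D$ be a multi-digraph with a $K$-certificate in which $m$ arcs are marked, and let $1\le d<K/2$ be an integer. In polynomial time one can compute a set $T\subseteq V$ of \emph{hubs} with $|T|\le4mL/d$, and a multi-digraph $D'$ with $c(D')\le c(D)$, together with a $(K-2d)$-certificate of $D'$.

Every arc of $D'$ is an unmarked arc of $D$ or one of at most $2m$ \emph{new} arcs. Each new arc is of one of three kinds:
\begin{enumerate}[(i),nosep]
\item \emph{inner}: it joins two visits to hubs;
\item \emph{final}: it is the last arc of its thread, and its tail is a visit to a hub;
\item \emph{initial}: it is the first arc of its thread, and its head is a visit to a hub.
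\end{enumerate}
\end{lemma}

The algorithm works with $y$ scaled by about $N$, so that the current solution is a multi-digraph $D$. It also maintains a set $H$ of \emph{settled} ordered pairs. An arc of $D$ is settled if it is a copy of a pair in $H$. The parameters are
\[
N=n^2,\qquad R=2L,\qquad d=Nq^2L^3,\qquad s=NqL .
\]
Here $R$ is the number of rounds, $2d$ is the connectivity given up in each round, and $s$ is a group size.

\begin{algo}\label{alg:main}\mbox{}

\smallskip
\noindent\textbf{Initialization.} Let $K=kN+2dR$ and $D=\lceil (K/k)\,y\rceil$. Let $H$ consist of all pairs of cost at most $2^{-R}\Delta$.

\smallskip
\noindent\textbf{Rounds.} For $i=1,\dots,R$, let $\theta=2^{i-R}\Delta$, call an arc \emph{cheap} if it costs at most $\theta$, and do the following.
\begin{enumerate}
\item\label{step:mark} \textbf{Mark.} Compute a $K$-certificate of $D$, and mark all cheap arcs that are not settled.

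\item\label{step:relax} \textbf{Relax.} Apply Lemma~\ref{lem:relax} to obtain hubs $T$. Replace $D$ by $D'$ and $K$ by $K-2d$.

\item\label{step:group} \textbf{Group.} For each hub $h$, sort the cheap final arcs with tail $h$ from highest head to lowest head. Cut this list into consecutive groups $\Gamma_1,\Gamma_2,\dots$ of $s$ arcs each, where the last group may be smaller. Redirect all arcs of $\Gamma_1$ to the highest head in $\Gamma_1$. For $j\ge1$, redirect all arcs of $\Gamma_{j+1}$ to the head that a cheapest arc of $\Gamma_j$ had before this step. Treat the tails of the cheap initial arcs with head $h$ symmetrically.

\item\label{step:lp} \textbf{Re-solve.} Let $D^\circ$ be $D$ without its cheap inner arcs, and let $B$ be the set of cheap ordered pairs of distinct hubs. Compute an optimal vertex $x$ of
\begin{equation}\label{lp:hub}
\min\bigl\{c(x)\;:\;x\in\mathbb{R}^B_{\ge0},\ \ D^\circ+x\text{ is $K$-connected}\bigr\},\tag{Hub LP}
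\end{equation}
and set $D=D^\circ+\lceil x\rceil$.

\item\label{step:settle} \textbf{Settle.} Add to $H$ every cheap pair that occurs in $D$.
\end{enumerate}

\noindent\textbf{Output.} Return $z=\lceil D/N\rceil$.
\end{algo}

\paragraph{Intuition.}
The surplus $2dR$ loosely resembles the ghost values in~\cite{HKZ24}. It is connectivity that the final solution does not need, and we spend it to make the intermediate LPs sparse. Unlike ghost values, it is supplied at the start and paid for by scaling $y$.

In a round with $m$ marked arcs there are only $O(mL/d)$ hubs. Steps~\ref{step:group} and~\ref{step:lp} therefore place all cheap new arcs on $O(mL/d+m/s)$ distinct pairs, which is much less than $m/N$. New arcs that are not cheap wait for a later round.

\section{Analysis of the Algorithm}\label{sec:analysis}

We first show that certificates exist. We then prove the relaxation lemma, which is the core of the paper. After that we bound the number of pairs settled in a round, the cost, and the running time.

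\subsection{Existence of Certificates}\label{sec:cert}

We use two theorems of Mader~\cite{Mad74,Mad82}; see also~\cite{Fra11}. To \emph{split off} two arcs $(u,v)$ and $(v,w)$ means to replace them by the arc $(u,w)$.

\begin{theorem}[Mader]\label{thm:mader}
Let $K\ge1$ be an integer.
\begin{enumerate}[(a),nosep]
\item Suppose that a $K$-connected multi-digraph has at least two vertices, and that deleting any arc destroys $K$-connectivity. Then some vertex has in-degree and out-degree exactly $K$.
\item Let $v$ be a vertex without loops whose in-degree equals its out-degree. Suppose that there are $K$ arc-disjoint paths from any vertex other than $v$ to any other such vertex. Then every arc leaving $v$ can be split off with some arc entering $v$ so that this property is preserved.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:cert}]
Suppose first that $D$ has a $K$-certificate. Let $S$ be a nonempty set that does not contain the top, and let $v$ be its highest vertex. From each visit to $v$, follow the thread forward to the first position higher than $v$. This position exists by (C1) and lies outside $S$, so the subwalk contains an arc leaving $S$. By (C2), the subwalks of different visits are arc-disjoint. By (C3), at least $K$ arcs leave $S$. Following the threads backward shows that at least $K$ arcs enter $S$. One side of every cut avoids the top, so $D$ is $K$-connected.

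Conversely, let $D$ be $K$-connected. We eliminate the vertices one at a time, from lowest to highest. We maintain a $K$-connected multi-digraph on the remaining vertices. Each of its arcs represents a walk of $D$ whose interior vertices have been eliminated.

While at least two vertices remain, delete arcs until no further arc can be deleted without destroying $K$-connectivity. In particular, all loops are deleted. The walks of the deleted arcs become threads. By Theorem~\ref{thm:mader}(a), some vertex $v$ now has in-degree and out-degree $K$. Eliminate $v$ by $K$ applications of Theorem~\ref{thm:mader}(b), concatenating the corresponding walks. When a single vertex remains, it is the top, and the walks of the remaining arcs become threads.

When a thread is completed, its ends are still present and its visits have been eliminated. This gives (C1). The elimination of $v$ creates $K$ visits to $v$, which gives (C3). At that moment these visits lie on $K$ different walks whose ends are higher than $v$. Later concatenations therefore put a higher visit between any two of them, which gives (C2).

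All deletions and splittings can be found by trying every candidate and testing connectivity with maximum flows.
\end{proof}

\subsection{Guarantees on the Cuts}\label{sec:cuts}

The hubs are chosen with the following lemma. Given a list of vertices and a set $T$, the \emph{prefix} of the list is the part before its first member of $T$. If the list avoids $T$, the prefix is the whole list.

\begin{lemma}\label{lem:hubs}
Given $p$ lists, each consisting of distinct vertices, and an integer $d\ge1$, one can find in polynomial time a set $T$ with $|T|\le2pL/d$ such that every vertex lies in at most $d$ prefixes.
\end{lemma}
\begin{proof}
Start with $T=\emptyset$. Call a vertex \emph{crowded} if it lies in more than $d$ prefixes, and let $\ell_i\le n$ be the number of crowded vertices in the $i$th prefix. As $T$ grows, the prefixes and the set of crowded vertices shrink, so no $\ell_i$ increases.

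Suppose that there are $w>0$ crowded vertices. Then $\sum_i\ell_i>dw$. Select the first $\lceil\ell_i/2\rceil$ crowded vertices of the $i$th prefix, for every $i$. This makes more than $dw/2$ selections, so some vertex is selected in more than $d/2$ lists. Add it to $T$. For each of these lists, $\ell_i$ was positive and drops to at most $\lceil\ell_i/2\rceil-1<\ell_i/2$.

Such a drop can happen at most $L$ times per list. Hence no crowded vertex remains after at most $2pL/d$ additions.
\end{proof}

We would like to cut the threads at the hubs and replace each piece that contains a marked arc by a single arc. Done naively, this fails for two reasons. A piece may visit the same vertex many times. Moreover, a bypassed visit may be the only one that separates two lower visits, as required by (C2). We resolve both problems by rearranging the threads before we shortcut them.

\begin{proof}[Proof of Lemma~\ref{lem:relax}]
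For each marked arc we form two lists. The first contains the vertices of the visits after the arc on its thread, in order. The second contains the vertices of the visits before it, in reverse order. In each list we keep only the first occurrence of every vertex. Let $T$ be the set that Lemma~\ref{lem:hubs} gives for these $2m$ lists, so that $|T|\le4mL/d$.

\paragraph{Runs and stretches.}
Cut the threads at all visits to hubs, and call an arc \emph{active} if its piece contains a marked arc. Below we rearrange the threads and deactivate some unmarked arcs. The following property holds now and will be maintained.
\begin{enumerate}[(A),nosep]
\item At every visit to a vertex outside $T$, the two adjacent arcs of the thread are both active or both inactive.
\end{enumerate}
A visit is \emph{loose} if its vertex is not a hub and its two arcs are active. Otherwise it is \emph{firm}. A \emph{run} is a maximal subwalk of a thread that consists of active arcs and whose interior positions are all loose visits. By (A), each extremity of a run is a visit to a hub or an end of the thread. A \emph{stretch} is a maximal block of consecutive loose visits joined by unmarked arcs.

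Initially every run contains a marked arc, so there are at most $m$ runs. For the same reason, every stretch directly follows or directly precedes a marked arc. A stretch contains no hub, so its vertices lie in the prefix of one of the two lists of that arc. Different stretches correspond to different lists. Thus
\begin{equation}\label{eq:load}
\text{initially, every vertex occurs in at most $d$ stretches.}
\end{equation}

\paragraph{Detaching a closed walk.}
Suppose that a thread has the form $\alpha\,v\,\beta\,v\,\omega$, where the two displayed positions are visits to the same vertex $v$ and the sequence $\beta$ is nonempty. Let $w$ be a highest position of $\beta$, and write $\beta=\beta_1\,w\,\beta_2$. To \emph{detach} between the two visits means to replace the thread by
\[
\text{the \emph{main} thread }\ \alpha\,v\,\omega
\qquad\text{and the \emph{closed} thread }\ w\,\beta_2\,v\,\beta_1\,w .
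\]
These two threads use the same arcs as the old one. We call the two displayed visits to $v$ the \emph{junctions}, and we call $w$ the \emph{apex}. The vertex of the apex loses one visit, because that visit turns into the two ends of the closed thread. All other vertices keep their number of visits.

\paragraph{The procedure.}
We process the vertices $v$ from highest to lowest, in two phases each.
\begin{enumerate}[(a),nosep]
\item While some stretch contains two visits to $v$, take two of them with no visit to $v$ in between. Detach between them, and deactivate all arcs of the closed thread.
\item While some thread contains two firm visits to $v$ such that all firm visits between them are lower than $v$, detach between them.
\end{enumerate}
Every detachment decreases the total number of visits, so the procedure runs in polynomial time. In phase (a) the closed thread comes from within a stretch, so no marked arc is ever deactivated.

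\begin{claim}\label{clm:inv}
While $v$ is processed, property (A) and the following invariants hold.
\begin{enumerate}[(I1),nosep]
\item Every firm visit is lower than both ends of its thread.
\item If $u$ is higher than $v$, then no stretch contains two visits to $u$, and between any two firm visits to $u$ on one thread there is a higher firm visit.
\item If $u=v$ or $u$ is lower than $v$, then between any two visits to $u$ on one thread there is a higher visit.
\end{enumerate}
Moreover, every apex is a loose visit that is higher than $v$.
\end{claim}
\begin{proof}
At the start, (I1) and (I3) follow from (C1) and (C2), and (I2) is vacuous. Consider a detachment at $v$. By (I3), the sequence $\beta$ is nonempty and the apex $w$ is higher than $v$.

We first check (I3), which is the same in both phases. Let $u$ be lower than $v$, and take two visits to $u$ on one of the new threads. Either a junction lies between them, or the sequence between them is unchanged. In both cases there is a higher visit between them. For $u=v$, take two consecutive visits to $v$ on one of the new threads. The sequence between them already lay between two visits to $v$ on the old thread, so it contains a higher visit.

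In phase (a), all visits in $\beta$ are loose and lie in one stretch. In particular, $w$ is loose. The main thread loses no firm visit, and its junction is loose. The affected stretch only loses visits. So (A), (I1), and (I2) persist on the main thread.

The closed thread is entirely inactive, so it satisfies (A) and all its visits are firm. By (I2), each vertex higher than $v$ occurs at most once in $\beta$. This gives (I2) on the closed thread. It also shows that $w$ is strictly higher than all other positions of $\beta$, which gives (I1).

In phase (b), all firm visits in $\beta$ are lower than $v$, so $w$ is loose. If $v$ is a hub, both junctions are firm. Otherwise, (A) shows that the four arcs at the two old visits are inactive, so the junctions are again firm. In both cases (A) persists.

The firm visits of the closed thread are not higher than $v$. This gives (I1) for that thread, and the second part of (I2) is vacuous there. The main thread loses no firm visit higher than $v$, so it still satisfies (I1) and (I2). Since the junctions are firm, no stretches merge. The only stretch that changes is the one containing $w$, which loses $w$ and may be split.

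Finally, when phases (a) and (b) have ended, $v$ itself has both properties in (I2). The invariants therefore hold when the next vertex is processed.
\end{proof}

\paragraph{Counting firm visits.}
Phase (a) only shortens runs. A detachment in phase (b) splits the run containing the apex into two runs, and it leaves all other runs intact. Each of these two runs reaches an end of its thread, and it continues to do so from then on. Neither of them can be split again, since a run that is split lies between two firm visits.

Thus every original run is split at most once, and there are never more than $2m$ runs. Likewise, every original stretch gives rise to at most two stretches. By~\eqref{eq:load}, every vertex occurs in at most $2d$ stretches at all times.

Let $v$ be a vertex other than the top. Until the processing of $v$ is complete, all apexes are higher than $v$. At that moment, $v$ therefore still has at least $K$ visits. At most one of them lies in each stretch, so at least $K-2d$ of them are firm. Afterwards no firm visit to $v$ is lost, because apexes are loose and arcs never become active. So $v$ ends with at least $K-2d$ firm visits.

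\paragraph{Shortcutting.}
After all vertices have been processed, delete every loose visit from its thread. This replaces each run by a single new arc and leaves the inactive arcs unchanged. The inactive arcs are unmarked, and by the triangle inequality the cost does not increase.

The resulting threads satisfy (C1) by (I1), and they satisfy (C2) by (I2), which now holds for all vertices. They satisfy (C3) with $K-2d$ by the count above. Discard all threads without visits, and let $D'$ consist of the arcs of the remaining threads.

Each extremity of a new arc is a visit to a hub or an end of its thread. They are not both ends, since such threads were discarded. Hence every new arc is inner, final, or initial.
\end{proof}

We can now verify that the algorithm maintains connectivity.

\begin{lemma}\label{lem:conn}
At the start and at the end of every round, $D$ is $K$-connected for the current value of $K$. The output $z$ is $k$-connected.
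\end{lemma}
\begin{proof}
The statement holds after the initialization. In a round, Step~\ref{step:relax} produces a certificate for the reduced value of $K$.

Step~\ref{step:group} replaces some ends of threads by vertices that are at least as high, and it changes no visit. So (C1)--(C3) still hold, and $D$ is $K$-connected by Lemma~\ref{lem:cert}.

In Step~\ref{step:lp}, the cheap inner arcs form a feasible solution of the Hub LP. (None of them is a loop, by (C2).) The LP therefore has an optimal vertex $x$, and $D^\circ+\lceil x\rceil$ is $K$-connected.

After $R$ rounds we have $K=kN$, so $\lceil D/N\rceil$ is $k$-connected.
\end{proof}

\subsection{Sparsity of the Intermediate Solutions}

The next lemma is a standard uncrossing argument~\cite{Jai01,MT04}. What matters here is that the bound depends on the number of hubs and not on $n$.

\begin{lemma}\label{lem:sparse}
Every vertex $x$ of the Hub LP has at most $4|T|$ nonzero entries.
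\end{lemma}
\begin{proof}
Fix $r\in V$ and let $w=D^\circ+x$. Every cut constraint has the form $w(\delta^+(S))\ge K$ or $w(\delta^-(S))\ge K$ for a nonempty set $S\subseteq V\setminus\{r\}$. Let $\mathcal F$ be the family of such sets with $w(\delta^+(S))=K$. Let $\chi_S$ be the incidence vector of $\delta^+(S)$, restricted to the support of $x$.

Suppose that $S,S'\in\mathcal F$ \emph{overlap}, meaning that they intersect and neither contains the other. Let $F$ be the set of arcs between $S\setminus S'$ and $S'\setminus S$, in either direction. Then
\[
2K=w(\delta^+(S\cap S'))+w(\delta^+(S\cup S'))+w(F).
\]
Hence $S\cap S'$ and $S\cup S'$ belong to $\mathcal F$, and $w(F)=0$. It follows that $\chi_S+\chi_{S'}=\chi_{S\cap S'}+\chi_{S\cup S'}$.

Let $\mathcal L$ be a maximal laminar subfamily of $\mathcal F$. We claim that its vectors span those of $\mathcal F$. If not, choose $S\in\mathcal F$ with $\chi_S$ outside the span so that $S$ overlaps as few members of $\mathcal L$ as possible. By maximality, $S$ overlaps some $S'\in\mathcal L$. The vector of $S\cap S'$ or of $S\cup S'$ is then outside the span as well. Both of these sets overlap fewer members of $\mathcal L$ than $S$ does, a contradiction.

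All arcs in the support of $x$ join two hubs, so $\chi_S$ depends only on $S\cap T$. The sets $S\cap T$ with $S\in\mathcal L$ form a laminar family on $T$, which has at most $2|T|$ distinct nonempty members. The tight constraints of the first form thus have rank at most $2|T|$ on the support. By symmetry, so do those of the second form. Since $x$ is a vertex, the size of its support equals the rank of all tight cut constraints on it.
\end{proof}

\begin{lemma}\label{lem:group}
Step~\ref{step:group} increases $c(D)$ by at most $2|T|s\theta$. After this step, the regrouped arcs are cheap and are copies of at most $2|T|+2m/s$ pairs, where $m$ is the number of marked arcs.
\end{lemma}
\begin{proof}
Consider the cheap final arcs with tail $h$. Each of them becomes a copy of one of the original arcs in this list, so it remains cheap. The redirected group $\Gamma_1$ costs at most $s\theta$. If $\Gamma_{j+1}$ exists, then $\Gamma_j$ has exactly $s$ arcs, so the redirected group $\Gamma_{j+1}$ costs no more than the original group $\Gamma_j$. The cost thus increases by at most $s\theta$.

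Each group uses a single pair, so a list of $m'$ arcs uses at most $1+m'/s$ pairs. The same statements hold for initial arcs. There are at most $2|T|$ lists, and together they contain at most $2m$ arcs.
\end{proof}

\subsection{Cost of the Output}

Let $D_0$ and $H_0$ be the values of $D$ and $H$ after the initialization, and let $D_i$ and $H_i$ be their values after round $i$. Write $c(H_i)$ for the cost of one copy of every pair in $H_i$.

\begin{lemma}\label{lem:round}
For $i=1,\dots,R$ we have
\[
c(D_i)\le\Bigl(1+\frac{48}{qL}\Bigr)c(D_{i-1})
\qquad\text{and}\qquad
c(H_i)\le c(H_{i-1})+\frac{5}{qL}\cdot\frac{c(D_{i-1})}{N}.
\]
\end{lemma}
\begin{proof}
At the start of round $i$, every arc of cost at most $\theta/2$ is settled, by the initialization or by Step~\ref{step:settle} of the previous round. Each of the $m$ marked arcs therefore costs more than $\theta/2$. With Lemma~\ref{lem:relax}, this gives
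\[
m\theta\le2c(D_{i-1})\qquad\text{and}\qquad |T|\theta\le\frac{8L}{d}\,c(D_{i-1}).
\]

Step~\ref{step:relax} does not increase the cost, and Step~\ref{step:group} adds at most $2|T|s\theta$. In Step~\ref{step:lp}, the optimal solution $x$ costs no more than the arcs it replaces. By Lemma~\ref{lem:sparse}, rounding it up adds at most $4|T|\theta$. The total increase is at most
\[
6|T|s\theta\le\frac{48Ls}{d}\,c(D_{i-1})=\frac{48}{qL}\,c(D_{i-1}).
\]

A cheap arc that was not marked is already settled. Every pair added in Step~\ref{step:settle} therefore comes from a regrouped arc or from the support of $x$. By Lemmas~\ref{lem:sparse} and~\ref{lem:group}, these pairs cost at most
\[
\Bigl(6|T|+\frac{2m}{s}\Bigr)\theta
\le\Bigl(\frac{48L}{d}+\frac4s\Bigr)c(D_{i-1})
=\Bigl(\frac{48}{q^2L^2}+\frac{4}{qL}\Bigr)\frac{c(D_{i-1})}{N}.
\]
The second bound of the lemma follows because $qL\ge48$.
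\end{proof}

\begin{lemma}\label{lem:cost}
The output satisfies $c(z)\le(1+240/q)\,c(y)$.
\end{lemma}
\begin{proof}
Since $k\ge q^3L^4$, the initial value of $K$ is
\[
kN+4Nq^2L^4\le\Bigl(1+\frac4q\Bigr)kN .
\]
By~\eqref{eq:diam} we have $\Delta\le c(y)/q$. Using $N=n^2\le2^R$, we obtain
\[
c(D_0)\le\Bigl(1+\frac4q\Bigr)Nc(y)+n^2\Delta\le\Bigl(1+\frac5q\Bigr)Nc(y)
\qquad\text{and}\qquad
c(H_0)\le n^22^{-R}\Delta\le\frac{c(y)}q .
\]
Let $M=(1+192/q)(1+5/q)\,c(y)$. Lemma~\ref{lem:round}, together with $R=2L$ and $q\ge96$, gives
\[
c(D_i)\le e^{96/q}c(D_0)\le NM\qquad\text{for all } i .
\]
Summing the second bound of Lemma~\ref{lem:round} over all rounds yields $c(H_R)\le c(y)/q+10M/q$.

In the last round $\theta=\Delta$, so every arc is cheap and $D_R$ is supported on $H_R$. Therefore
\[
c(z)\le\frac{c(D_R)}{N}+c(H_R)\le\Bigl(1+\frac{10}{q}\Bigr)M+\frac{c(y)}{q}\le\Bigl(1+\frac{240}{q}\Bigr)c(y),
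\]
where the last step again uses $q\ge96$.
\end{proof}

\subsection{Running Time and Proof of the Rounding Theorem}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:main} runs in time polynomial in $k$ and the input size.
\end{lemma}
\begin{proof}
We may assume that all entries of $y$ are at most $k$, since truncating them at $k$ preserves $k$-connectivity and does not increase the cost. We always have $K=O(kn^2)$, so $D_0$ has $O(kn^4)$ arcs.

Steps~\ref{step:relax} and~\ref{step:group} do not increase the number of arcs. Every positive entry of a vertex of the Hub LP occurs in a tight cut constraint, so it is at most $K$. Step~\ref{step:lp} therefore adds at most $4nK$ arcs. As there are $O(\log n)$ rounds, the number of arcs remains polynomial.

Steps~\ref{step:mark} and~\ref{step:relax} then take polynomial time by Lemmas~\ref{lem:cert} and~\ref{lem:relax}. The constraints of the Hub LP have integral data of polynomial size and can be separated by minimum cut computations. An optimal vertex can thus be found in polynomial time~\cite{GLS81}. The remaining steps are immediate.
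\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
The output of Algorithm~\ref{alg:main} is integral by construction and $k$-connected by Lemma~\ref{lem:conn}. Lemma~\ref{lem:cost} bounds its cost, and Lemma~\ref{lem:time} bounds the running time.
\end{proof}

\end{document}
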